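# Uniqueness of Gibbs measures for bipartite dimer models in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weighted bipartite dimer model, periodic under a one-ended amenable group, has a unique equilibrium state, and that this state is tail trivial. Planarity is not assumed. For $\mathbb Z^d$-periodic graphs, $d\ge2$, we deduce that each mean current in the interior of the Newton polytope carries exactly one ergodic Gibbs measure. This extends Sheffield's planar classification to all dimensions. In particular, domino tilings of $\mathbb Z^d$ have a unique measure of maximal entropy, and uniform tilings of tori converge to it. The results also apply to the restricted-permutation shifts of Li and Schmidt.

## 1. Introduction

Let $G$ be a connected, locally finite bipartite graph with black and white vertices. Let a countable amenable group $\Gamma$ act on $G$ by colour-preserving automorphisms, freely on vertices and with finitely many orbits. Fix invariant edge weights $w_f>0$. We assume throughout:

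**(H)** $G$ has an invariant fractional perfect matching that is positive on every edge.

This says that every edge is used by some invariant random perfect matching. It holds for all regular graphs.

For an invariant random edge set $M$, with entropy $h(M)$ per group element, put
$$\Phi(M)=h(M)+\sum_{f\in E(G)/\Gamma}\mathbb P(f\in M)\log w_f .$$
The *pressure* $P$ is the maximum of $\Phi$ over invariant random perfect matchings. Maximizing laws are *equilibrium states*. A random perfect matching is *Gibbs* if, given its edges not contained in a finite vertex set, its remaining edges are chosen with probability proportional to the product of their weights.

**Theorem A.** *If $G$ is one-ended, there is exactly one equilibrium state $\mu$. It has trivial tail $\sigma$-field and trivial Pinsker factor.*

By Stallings' theorem, the hypothesis says that $\Gamma$ is infinite and not virtually $\mathbb Z$. It cannot be dropped: the unweighted bi-infinite path has two ergodic equilibrium states.

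For $\Gamma=\mathbb Z^d$, fix an equivariant map $\operatorname{pos}$ from vertices to $\mathbb Z^d$. For an edge $f=xy$ with $x$ black, let $\vec f=\operatorname{pos}(y)-\operatorname{pos}(x)$. The *mean current* of $M$ is $\sum_{f\in E(G)/\Gamma}\mathbb P(f\in M)\vec f$. The possible mean currents form the *Newton polytope* $\mathcal N$.

**Theorem B.** *Let $\Gamma=\mathbb Z^d$ with $d\ge2$, and let $s\in\operatorname{int}\mathcal N$. There is exactly one ergodic Gibbs measure with mean current $s$. It is tail trivial, and it is the unique maximizer of $\Phi$ among invariant measures with mean current $s$.*

**Corollary C.** *Let $G$ be one-ended. Let $\Delta_n$ be finite-index normal subgroups of $\Gamma$ such that each $g\ne1$ lies in only finitely many of them. Then the dimer measures on $G/\Delta_n$, lifted to $G$, converge to $\mu$. Their partition functions satisfy $[\Gamma:\Delta_n]^{-1}\log Z_n\to P$.*

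**Dominoes.** Take $G=\mathbb Z^d$, $w\equiv1$, and $\Gamma$ the even translations. For every $d\ge2$, domino tilings have a unique measure of maximal entropy, which is the limit of the uniform measures on even tori. Each mean current in the open cross-polytope carries a unique ergodic Gibbs measure.

**Restricted permutations.** Li and Schmidt [LS], following [SS], study the shift $X_{\mathsf A}$ of permutations $\sigma$ of $\Gamma$ with $g^{-1}\sigma(g)\in\mathsf A$. For a nonnegative $f$ with finite support $\mathsf A$, their permanent $\operatorname{per}(f)$ is the pressure of $\log f$. This is the dimer model on two copies of $\Gamma$, with edges $(g,ga)$ of weight $f_a$.

Suppose $\mathsf A\mathsf A^{-1}$ generates $\Gamma$ and $\Gamma$ is not virtually cyclic. Then every such $f$ has a unique equilibrium state. If $\Gamma$ is residually finite, weighted periodic points equidistribute to it and have growth rate $\operatorname{per}(f)$. The growth-rate question is left open in [LS, §6], even for $\mathbb Z^2$.

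### Earlier work

Burton and Pemantle [BP] treated the measure of maximal entropy for dominoes in $\mathbb Z^2$. Sheffield [Sh] proved uniqueness at each slope for periodic *planar* bipartite graphs, and Kenyon, Okounkov and Sheffield [KOS] described these measures. Their proofs use height functions, planar topology and determinants.

For $\mathbb Z^3$, Chandgotia, Sheffield and Wolfram [CSW] proved that the maximal entropy is strictly concave in the mean current on the interior of the octahedron. They also showed that it is attained by an ergodic Gibbs measure. Uniqueness was left open. To our knowledge it was unknown for every $d\ge3$, even for the measure of maximal entropy. General shifts of finite type can have several such measures, even when strongly irreducible [BS].

Csikvári [Cs] proved convergence of the perfect matching entropy for vertex-transitive bipartite graphs. The growth-rate part of Corollary C extends his argument. Convergence of the measures needs Theorem A.

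Long-range order and macroscopic double-dimer loops on tori were proved for $d\ge3$ in [T, QT]; see [KTW] for extensions. Together with Corollary C, [QT] shows that two independent samples of $\mu$ on $\mathbb Z^d$, $d\ge3$, differ along infinite paths. So the planar strategy of ruling out such paths is not available.

### Method

We borrow the swapping of infinite paths from [Sh, CSW], the switching of finite alternating paths from [HL, KRS, Cs], and patching by Hall's theorem from [CSW]. There are two new steps.

1. If uniqueness fails, the local phase at a site is controlled by a *single* infinite path (§3).
2. We cut two independent such paths and splice them together. An entropy count shows that the splice cannot be detected (§4).

In §§5–6 we show that a splice can be detected unless one path controls all of $\Gamma$ and divides it into a past and a future that are deterministic near infinity. This is impossible with one end. Section 7 proves Corollary C and Theorem B.

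## 2. Preliminaries

Random objects are equivariant functions on a *system*, meaning a measure-preserving action of $\Gamma$ on a standard probability space. We call elements of $\Gamma$ *sites*, and view edge sets as finite-valued processes indexed by sites. Positive constants $c,C$ may change from line to line.

The mass transport principle says that $\mathbb E\sum_gT(1,g)=\mathbb E\sum_gT(g,1)$ for equivariant $T\ge0$. It implies that one cannot equivariantly assign a nonempty finite set of sites or vertices to an infinite path. In particular, an infinite path that meets a vertex orbit meets it infinitely often in both directions.

For a finite-valued process $X$ and an invariant $\sigma$-field $\mathcal A$, let $h(X\mid\mathcal A)=\lim H(X_\Lambda\mid\mathcal A)/|\Lambda|$ along right Følner sets. We use the chain rule, upper semicontinuity, and the fact that this limit is the infimum over all finite $\Lambda$; see [KL, WZ].

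The Pinsker $\sigma$-field $\Pi$ of a system is generated by its zero-entropy processes. It satisfies $h(X\mid\mathcal A\vee\Pi)=h(X\mid\mathcal A)$. We define $\Phi(\,\cdot\mid\mathcal A)$ using conditional entropy. For a tuple, $\Phi$ uses the joint entropy and the sum of the weight terms.

We will also use the following fact.

**(Z)** *Consider an $\mathcal A$-measurable equivariant family of disjoint infinite sets of sites or edges. If $\mathcal A$ determines $X$ up to one binary choice on each set, then $h(X\mid\mathcal A)=0$.*

Indeed, for sites, the number of sets meeting a Følner set $\Lambda$ is $\sum_g|K_g\cap\Lambda|^{-1}$. Here $g$ runs over the covered sites of $\Lambda$, and $K_g$ is the set containing $g$. This sum has expectation $o(|\Lambda|)$. The case of edges is the same.

Call $(M_1,\dots,M_k)$ an *equilibrium tuple* if its entries are perfect matchings and its value of $\Phi$ is $kP$. By subadditivity, its subtuples are also equilibrium tuples.

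**Lemma 1.** *In any system containing an equilibrium tuple, the $M_i$ are conditionally independent and conditionally Gibbs given $\Pi$. The conditional law of $M_i$ given $\Pi$ equals its conditional law given its own tail $\sigma$-field.*

*Proof.* The tuple maximizes $\Phi(\,\cdot\mid\Pi)$ among all joinings with the Pinsker factor. The relative Lanford–Ruelle theorem [BGMT, Theorem 1.2(b)] says that such a maximizer on a shift of finite type is conditionally Gibbs.

Let $\kappa_U$ be the Gibbs kernel of a finite vertex set $U$. For local functions $\varphi_i$ we obtain
$$\mathbb E\Big[\prod_i\varphi_i(M_i)\Bigm|\Pi\Big]=\mathbb E\Big[\prod_i\kappa_U\varphi_i(M_i)\Bigm|\Pi\Big].$$
As $U$ increases, $\kappa_U\varphi_i(M_i)$ converges in $L^2$ to the conditional expectation of $\varphi_i(M_i)$ given the tail of $M_i$. It remains to show that this limit is $\Pi$-measurable.

Let $(\xi_g)$ be the process of translates of the limit. Let $U$ be the union of the translates of a fundamental domain by a Følner set $\Lambda$. For all but $o(|\Lambda|)$ sites $g\in\Lambda$, the kernel $\kappa_U$ approximates $\xi_g$ with $L^2$ error $o(1)$. All these approximations depend only on the $o(|\Lambda|)$ edges leaving $U$. If $a$ is not an atom of $\xi_1$, Fano's inequality shows that $(1_{\{\xi_g>a\}})_g$ has zero entropy. ∎

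For a matching $N$, a *monomer* is an uncovered vertex. Let $\rho(N)$ be the expected number of monomers in a fundamental domain. Put
$$P(\lambda)=\max_N\big(\Phi(N)+\rho(N)\log\lambda\big),$$
where $N$ ranges over invariant random matchings. The *infinite paths* of a pair of perfect matchings are the infinite components of their symmetric difference.

**Lemma 2.**

(a) *For $0<\lambda\le1$ we have $P\le P(\lambda)\le P+C\lambda$.*

(b) *Suppose $\limsup_{\lambda\to0}(P(\lambda)-P)/\lambda>0$. Then there is an equilibrium state $\mu_+$ such that, for two independent samples, every edge lies on an infinite path with positive probability.*

*Proof.* The monomer–dimer model with monomer weight $\lambda>0$ has a unique Gibbs measure $\mu_\lambda$ [HL, vdB]. It is therefore the limit of the measures on finite subgraphs. By the Lanford–Ruelle theorem, it is also the maximizer defining $P(\lambda)$.

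Its monomer density $\rho_\lambda$ satisfies $\rho_\lambda\log(1/\lambda)\le C$, since $P(\lambda)\ge P$. By upper semicontinuity, $P(0+)=P$, and limit points of $\mu_\lambda$ as $\lambda\to0$ are equilibrium states. Convexity in $\log\lambda$ gives
$$P(\lambda)-P=\int_0^\lambda\rho_t\,\frac{dt}t.\tag{1}$$

First work on a finite graph, with independent samples $N,N'$. Let $q(x)$ be the probability that $x$ is a monomer. For edges $uv$ and $u'v$ we claim
$$\frac{w_{uv}}{\lambda^2}\,q(u)q(v)\le\mathbb P\big(uv\in N'\setminus N\text{ and lies on no cycle of }N\triangle N'\big),\tag{2}$$
$$q(u)\,\mathbb P(u'v\in N')\le Cq(u').\tag{3}$$
Suppose $N$ misses $u$, and let $\pi$ be the possibly trivial path of $N\triangle N'$ starting at $u$.

If $N'$ misses $v$, then $v\notin\pi$ by bipartiteness. Swap the matchings on $\pi$ and add $uv$ to the second. This injection multiplies the weight by $w_{uv}/\lambda^2$, which proves (2).

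For (3), suppose $u'\ne u$ and $u'v\in N'$. If $u'v\notin\pi$, swap all of $\pi$. Otherwise $\pi$ visits $u'$ just before $v$, and we swap its part from $u$ to $u'$. Then replace $u'v$ by $uv$ in the second edge set. In each case this is an injection into pairs of matchings of which one misses $u'$, and it multiplies the weight by $w_{uv}/w_{u'v}$. This proves (3).

Both inequalities pass to $\mu_\lambda$, if in (2) we only exclude cycles up to a fixed length.

We claim that the values of $q$ on black vertices are uniformly comparable as $\lambda\to0$. Otherwise, choose a sequence $\lambda\to0$ along which the edge probabilities and the ratios $q(u)/\max_{\rm black}q$ converge, with some ratio tending to zero. Let $X$ be the set of black orbits with positive limiting ratio, and let $X^+$ be its neighbourhood in $G/\Gamma$.

The limiting edge probabilities form a fractional perfect matching. By (3), it matches $X^+$ only to $X$, so $|X^+|\le|X|$. But $X$ is nonempty and proper, so (H) and connectedness give $|X^+|>|X|$. This proves the claim.

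The same holds for white vertices. Black and white monomers have equal density, since (H) forces equally many orbits of each colour. Hence $q(x)\asymp\rho_\lambda$ for every $x$. Now (2) gives $\rho_\lambda\le C\lambda$, and (1) gives (a).

Under the hypothesis of (b), (1) gives $\rho_\lambda\ge c\lambda$ along a sequence tending to zero. Along it the left side of (2) is bounded below. Any limit point $\mu_+$ then has the stated property. ∎

## 3. A single path controls the phase

Suppose that, for every equilibrium state and every finite edge set $F$, the variable $\mathbb P(F\subset M\mid\Pi)$ is almost surely constant. Two equilibrium states can be mixed using an invariant coin, which is $\Pi$-measurable. So the constants do not depend on the state, and Lemma 1 yields all of Theorem A.

**From now until the end of §6, assume that constancy fails.** Choose a set $F=F_0\sqcup\{f_0\}$ of least size for which it fails, and an equilibrium state $\mu$ witnessing this. By minimality and the mixing argument, $\mathbb P(gF_0\subset M\mid\Pi)$ equals one constant $\beta>0$ for all equilibrium states.

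For any $M$ with an equilibrium law, put
$$p_g(M)=\mathbb P(gF\subset M\mid\Pi).$$
By Lemma 1, this does not change when the system is extended.

Let $Y=(M_0,M_1)$ be independent samples of $\mu$, and set
$$D_g=p_g(M_0)-p_g(M_1).$$
Then $\mathbb P(D_1\neq0)>0$. Give the infinite paths $\gamma$ of $Y$ independent uniform labels $t(\gamma)\in\{0,1\}^{\mathbb N}$. For a set $Z$ of infinite paths, let $Y^Z=(M_0^Z,M_1^Z)$ be obtained by swapping the two matchings on those paths.

**Proposition 3.** *To every site $g$ with $D_g\ne0$ one can assign an infinite path $\gamma_g$, as an equivariant function of $(Y,t)$, with the following properties. The label $\tau_g=t(\gamma_g)$ is $\Pi$-measurable. For every invariant random set $Z$ of infinite paths, in any extension of the system,*
$$p_g(M_0^Z)=p_g(M_0)-D_g1_{\{\gamma_g\in Z\}}.\tag{4}$$
*The last term is read as zero when $D_g=0$.*

*Proof.* By (Z), $Y^Z$ and $Y$ have the same entropy. They have the same weight terms, so $Y^Z$ is an equilibrium pair.

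For any equilibrium pair $(N_0,N_1)$, Lemma 1 gives
$$p_g(N_0)\,p_g(N_1)=\mathbb P(gF\subset N_0\cap N_1\mid\Pi),$$
$$p_g(N_0)\pm p_g(N_1)=\beta^{-1}\,\mathbb E\big[1_{\{gF_0\subset N_0\cap N_1\}}\big(1_{\{gf_0\in N_0\}}\pm1_{\{gf_0\in N_1\}}\big)\bigm|\Pi\big].\tag{5}$$
The integrands for the product and for the sum depend only on the multigraph $N_0+N_1$. Hence swapping preserves the unordered pair $\{p_g(M_0),p_g(M_1)\}$.

Define
$$\sigma_g=\beta^{-1}1_{\{gF_0\subset M_0\cap M_1\}}\big(1_{\{gf_0\in M_0\}}-1_{\{gf_0\in M_1\}}\big),$$
$$L_g(Z)=\mathbb E\big[\sigma_g1_{\{gf_0\text{ lies on a path of }Z\}}\mid\Pi\big].$$
By (5), $p_g(M_0^Z)=p_g(M_0)-L_g(Z)$. So $L_g(Z)$ does not change when the system is extended, and
$$L_g(Z)\in\{0,D_g\}.$$
It is also additive over disjoint sets $Z$.

Swapping a fixed finite cycle preserves the conditional Gibbs law. It reverses the sign of $\sigma_g$ when the cycle contains $gf_0$. Thus finite cycles contribute nothing to $\mathbb E[\sigma_g\mid\Pi]=D_g$, and $L_g(\text{all paths})=D_g$.

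Now work on $\{D_g\ne0\}$. For a cylinder $I\subset\{0,1\}^{\mathbb N}$, let $Z_I$ be the set of paths with label in $I$. Exactly one cylinder of each length has $L_g(Z_I)=D_g$. These cylinders are nested, so they define a $\Pi$-measurable point $\tau_g$.

If $\tau_g\notin I$, additivity and the two-value property give $L_g(Z\cap Z_I)=0$ for every $Z$. Sum over the cylinders of length $n$ and let $n\to\infty$. We get
$$L_g(Z)=\mathbb E\big[\sigma_g1_{\{gf_0\text{ lies on a path of }Z\text{ with label }\tau_g\}}\mid\Pi\big].\tag{6}$$

Take $Z$ to be all paths. Then (6) shows that $\tau_g$ is the label of a path with positive conditional probability. On that event, mass transport shows that $K_g=\{k:D_k\ne0,\ \tau_k=\tau_g\}$ is infinite. Since $K_g$ is $\Pi$-measurable, it is almost surely infinite.

Let $X_g^Z$ be the indicator that $\tau_g$ is the label of a path in $Z$. It is constant on each set $K_g$. By (Z), $h(X^Z)=h(X^Z\mid\Pi)=0$, so $X^Z$ is $\Pi$-measurable. Distinct paths have distinct labels, so we may take $X^Z_g$ out of (6) and obtain $L_g(Z)=X^Z_gD_g$.

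Taking all paths once more shows that $\tau_g$ is almost surely the label of a path $\gamma_g$. This gives (4). ∎

The *tube* of a path $\gamma$ is $K(\gamma)=\{g:\gamma_g=\gamma\}$, which may be empty. The partition of $\{g:D_g\neq0\}$ into tubes is $\Pi$-measurable.

Fix an enumeration of the edges of $G$. The *anchor* $a_g$ is the edge $gf$ of $\gamma_g$ with $f$ as early as possible. This choice is equivariant.

## 4. Cutting and splicing

Let $(Y',t')$, with $Y'=(M_0',M_1')$, be an independent copy of $(Y,t)$. Primes denote its associated objects. Call $(Y,t,Y',t')$ the *input*. **From here on, $\Pi$ is the Pinsker $\sigma$-field of the input**, unless stated otherwise.

Fix an edge $uv$ and two cylinders $I,I'$ of labels, possibly the whole label space. An infinite path of $Y$ is *usable* if it meets $\Gamma u$ and its label is in $I$. Orient each path of $Y$ so that it leaves vertices of the colour of $u$ along $M_0$. Make the same definitions for $Y'$, using $v$, $I'$ and $M_0'$.

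For small $\varepsilon>0$, perform the following construction.

1. Independently of the input, give the sites i.i.d. marks $m_g\in\{0,\mathsf c,\mathsf c',\mathsf j\}$. Each nonzero value has probability $\varepsilon$. Call $gu$ and $gv$ *marked* if $m_g\ne0$.
2. Cut the usable paths of $Y$ at the vertices $gu$ with $m_g=\mathsf c$. Cut those of $Y'$ at the vertices $gv$ with $m_g=\mathsf c'$. Give each resulting finite segment an independent fair bit.
3. Call $g$ a *junction* if $m_g=\mathsf j$, the vertex $gu$ lies in a segment of $Y$, the vertex $gv$ lies in a segment of $Y'$, and no other $\mathsf j$-marked site $k$ has $ku$ in the first segment or $kv$ in the second.
4. On the edges of a segment of $Y$, let $z$ equal its bit. The exception is a segment containing $gu$ for a junction $g$: there, set $z=0$ before $gu$ and $z=1$ after it. Set $z=0$ on all other edges. Define $z'$ in the same way from $Y'$ and $gv$.
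5. Put $Q_i=M_i\triangle\{z=1\}$ and $Q'_i=M'_i\triangle\{z'=1\}$, and form the multigraph
$$V=Q_0+Q_0'+\sum_{g\text{ a junction}}g(uv).$$

At a junction, $Q_0$ misses $gu$ and $Q_0'$ misses $gv$. The added edge restores degree two at both vertices. Thus $V$ has degree two everywhere except at cuts, where its degree is one, two or three.

A *near-matching* is an edge set with degrees at most two whose *defects*, the vertices of degree different from one, are all marked. We also require that at most one of $gu,gv$ is a defect, for each $g$. Write $\rho(Q)$ for the density of defects. The four sets $Q_i,Q_i'$ are near-matchings.

**Lemma 4.** *For every invariant near-matching $Q$ and $0<\lambda\le1$,*
$$\Phi(Q)\le P(\lambda)+\rho(Q)\log(1/\lambda)+C\varepsilon.\tag{7}$$
*Next, let $X$ be a finite-valued process. Let $A\in\sigma(X)$ satisfy $A\subset\{m_1\in\mathcal S\}$, where $\mathcal S$ consists of two nonzero marks. Let $\mathcal E\in\sigma(X)\vee\Pi$ and $T\ge0$, with $T=0$ if $\mathsf j\in\mathcal S$. Then*
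$$h(X)-h(X\mid m)\ge\mathbb P(A)\log\frac1\varepsilon+\varepsilon\Big(T\,\mathbb P(\mathcal E\mid m_1=\mathsf j)-e^T\mathbb P(\mathcal E)-4\Big).\tag{8}$$

*Proof.* At each vertex of degree two, choose one incident edge of $Q$ equivariantly and delete it. The result is a matching $N$ with monomer density at most $\rho(Q)$.

A deleted edge either ends at a monomer of $N$ or joins two defects. Edges of the first kind cost $O(1)$ bits per monomer to specify. Edges of the second kind have density $O(\varepsilon^2)$. Hence $h(Q\mid N)\le C\varepsilon$. The weight terms differ by $O(\varepsilon)$, and (7) follows.

For (8), the chain rule and independence of the marks give
$$h(X)-h(X\mid m)=h(m\mid\Pi)-h(m\mid X,\Pi)\ge I(m_1;X,\Pi).$$
Mutual information is at least $\mathbb E\psi-\widetilde{\mathbb E}(e^\psi-1)$ for every bounded $\psi$, where $\widetilde{\mathbb E}$ refers to the product of the two marginal laws. Take
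$$\psi=\log(1/\varepsilon)\,1_{\{m_1\in\mathcal S\}}1_A+T\,1_{\{m_1=\mathsf j\}}1_{\mathcal E},$$
and use $\mathbb P(A)\le2\varepsilon$. ∎

Let $Q$ be one of the four sets $Q_i,Q_i'$. Apply (8) with $T=0$, taking for $A$ the event that $Q$ has a defect at $u$ or $v$. Together with (7), this gives
$$\Phi(Q\mid m)\le P(\lambda)+\rho(Q)\log(\varepsilon/\lambda)+C\varepsilon.\tag{9}$$
The four sets determine $(Y,Y')$ up to one bit per infinite path, and they have the same total weight terms as $(Y,Y')$. By (Z),
$$\Phi(Q_0,Q_1,Q_0',Q_1'\mid m)\ge4P.\tag{10}$$

**Lemma 5.** *We may choose $\mu$ so that every vertex lies on an infinite path of $Y$ with positive probability.*

*Proof.* By Proposition 3, some vertex $u$ has this property. Run the construction with all labels allowed, but declare no junctions. Inequalities (9) and (10) still hold, and $\rho(Q_0)\ge c\varepsilon$.

Take $\lambda=R\varepsilon$ with $R>1$, and sum (9) over the four sets. Then
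$$4P\le4P(R\varepsilon)-c\varepsilon\log R+C\varepsilon.$$
For large fixed $R$, this verifies the hypothesis of Lemma 2(b). Replace $\mu$ by $(\mu+\mu_+)/2$. The variable $p_1$ remains nonconstant. ∎

We make this choice from now on, and let $uv,I,I'$ be arbitrary again. The next proposition says that junctions cannot be detected.

**Proposition 6.** *There is a constant $C$, independent of $\varepsilon$, such that for all $\mathcal E\in\sigma(V)\vee\Pi$ and $T\ge0$,*
$$T\,\mathbb P(\mathcal E\mid m_1=\mathsf j)\le C+e^T\,\mathbb P(\mathcal E).\tag{11}$$

*Proof.* Apply (9) to $Q_1$ and $Q_1'$ with $\lambda=\varepsilon$. Lemma 2(a) and (10) give
$$\Phi(Q_0,Q_0'\mid m)\ge2P-C\varepsilon.$$

We split $V$ into two near-matchings $N,N'$. At each vertex of degree three, temporarily detach an edge of multiplicity one. The resulting bipartite multigraph has maximum degree two, so each component has a proper edge colouring with two colours. On components touching no marked vertex, keep the colouring $(Q_0,Q_0')$. On the others, choose a proper colouring by a fair coin. Then reattach the edges.

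Now $N+N'=V$ and $\rho(N)+\rho(N')=\mathbb P(A)$, where
$$A=\{u\text{ or }v\text{ has degree}\ne2\text{ in }V\}\subset\{m_1\in\{\mathsf c,\mathsf c'\}\}.$$

Given $m$, the restrictions of $Q_0,Q_0'$ to edges at marked vertices have entropy $O(\varepsilon)$. These restrictions and $(N,N')$ determine $(Q_0,Q_0')$, because the old colours alternate at every unmarked vertex. Therefore
$$\Phi(N,N'\mid m)\ge2P-C\varepsilon.$$
On the other hand, (7) with $\lambda=\varepsilon$ gives
$$\Phi(N,N')\le2P+\mathbb P(A)\log(1/\varepsilon)+C\varepsilon.$$
Subtract, and compare with (8) for $X=(N,N')$. The terms containing $\log(1/\varepsilon)$ cancel. Dividing by $\varepsilon$ gives (11). ∎

## 5. Reading the phase far from a junction

Put $\zeta_g=z(a_g)$ and $\zeta'_g=z'(a'_g)$, with value zero when the anchor is undefined. Let
$$x_g=\zeta_gD_g+\zeta_g'D_g'.$$

**Lemma 7.** *There is a sequence $\varepsilon\to0$ with the following property. For every $\delta>0$ there are a finite edge set $W$ and an equivariant estimator $\hat x_g$ such that*
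$$\mathbb P(\hat x_1\ne x_1)\le\delta$$
*for all small $\varepsilon$ in the sequence. The estimator is a function, not depending on $\varepsilon$, of $\Pi$-measurable data and of $V$ on $gW$.*

*Proof.* Pass to a sequence along which the joint law of the input and $(z,z')$ converges. The input marginal is fixed. So expectations also converge for bounded functions that are measurable in the input and depend on finitely many coordinates of $(z,z')$, even when those coordinates are chosen by the input.

In the limit, $z$ and $z'$ are constant along infinite paths, and so define invariant sets of paths $Z,Z'$. Junction edges disappear, and $V=M_0^Z+M_0'^{\,Z'}$. By (Z), the two summands form an equilibrium pair. By (4),
$$p_g(M_0^Z)+p_g(M_0'^{\,Z'})=p_g(M_0)+p_g(M_0')-x_g.$$

The left side is a measurable function of $V$. To see this, take two copies of the equilibrium pair that are conditionally independent given $V$. Apply (5), with the plus sign, in their joint system and with its Pinsker $\sigma$-field. Both copies give the same value. A random variable that agrees with a conditionally independent copy of itself given $V$ is $V$-measurable.

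Approximate this function in probability by a local function of $V$. Round the resulting estimate of $x_g$ to the nearest element of the $\Pi$-measurable set $\{0,D_g,D_g',D_g+D_g'\}$. This gives error probability less than $\delta$ in the limit, and hence for small $\varepsilon$ in the sequence. ∎

A *sampler* is a sequence of random pairs of sites $(g_n,k_n)$, possibly undefined. They are chosen using only $\Pi$-measurable data and fresh independent randomness, and need not be equivariant. We require the following for $g_n$, and likewise for $k_n$.

- **(S1)** $\mathbb P(g_n\in\mathcal Z)\le\mathbb P(1\in\mathcal Z)$ for every invariant random set of sites $\mathcal Z$ that does not use the fresh randomness.
- **(S2)** $\mathbb P(y\in H(g_n))\to0$ for every vertex $y$ and every equivariant family of finite vertex sets $H(g)$ determined by the input.

Deterministic sequences tending to infinity are samplers. So are their restrictions to a $\Pi$-measurable event.

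Write $\gamma$ for the infinite path of $Y$ through $u$, and $\gamma'$ for that of $Y'$ through $v$, when they exist. Let $\mathcal J$ be the event that both exist and are usable. For $g\in K(\gamma)$, let $\eta_g=1$ if $a_g$ comes after $u$ on $\gamma$, and $\eta_g=0$ otherwise. Define $\eta_g'$ on $K'(\gamma')$ in the same way, using $v$.

**Lemma 8.** *Fix $j\in\{0,1\}$ and a sampler. Suppose that, whenever the sampled sites are defined:*

- *they lie in a common tube, and if $j=1$ also in a common primed tube;*
- *at each of them, $x_g$ determines $\zeta_g+j\zeta_g'\bmod2$ by a $\Pi$-measurable rule not depending on $\varepsilon$.*

*Let $E_n$ be the event that $\mathcal J$ holds, both sites lie in $K(\gamma)$ (and in $K'(\gamma')$ if $j=1$), and $\eta+j\eta'$ has different parities at the two sites. Then $\mathbb P(E_n)\to0$.*

*Proof.* Fix $\delta$ and the estimator of Lemma 7. Apply the rule to $\hat x_{g_n}$ and $\hat x_{k_n}$, extending it arbitrarily where it is undefined. Let $\mathcal E_n$ be the event that the two answers differ. Inequality (11) applies to $\mathcal E_n$, by averaging over the fresh randomness.

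For fixed $n$, the probability of a mark between two anchors on the same path tends to zero with $\varepsilon$. Hence
$$\limsup_{\varepsilon\to0}\mathbb P(\mathcal E_n)\le2\delta.\tag{12}$$

We now bound $\mathbb P(\mathcal E_n\mid m_1=\mathsf j)$ from below. Changing $m_1$ from $0$ to $\mathsf j$ does not change the segments. On $\mathcal J$, let $\mathcal G$ be the event that this change makes the site $1$ a junction.

Given any input in $\mathcal J$, the event $\mathcal G$ has probability at least
$$c_0=e^{-9}(1-4e^{-2})>0$$
for small $\varepsilon$. Indeed, look at the next $\lceil2/\varepsilon\rceil$ vertices of $\Gamma u$ in each direction along $\gamma$, and likewise at those of $\Gamma v$ along $\gamma'$. With probability at least $e^{-9}$, none of the corresponding sites is marked $\mathsf j$. Given this, each of the four stretches lacks a cut with probability at most $e^{-2}$.

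On $\mathcal G$, changing $m_1$ to $\mathsf j$ adds the edge $uv$ and alters $z,z'$ only on the two segments through $u$ and $v$. It affects no other junction.

Let $H(g)$ consist of the endpoints of the edges in $gW\cup\{a_g,a_g'\}$, together with all vertices lying between two such edges on an infinite path of $Y$ or $Y'$. This set is finite. By (S2),
$$r_n=\mathbb P\big(\{u,v\}\cap(H(g_n)\cup H(k_n))\ne\varnothing\big)\to0.$$

Suppose $\mathcal G$ holds and $u,v\notin H(g)$. Then the edges of $\gamma$ relevant to $(\hat x_g,x_g)$ lie on one side of $u$, and those of $\gamma'$ lie on one side of $v$. So $(\hat x_g,x_g)$ has the same value as in one of four comparison configurations. These are obtained by setting $m_1=0$ and prescribing the bits of the two segments.

On $\mathcal J$, the law of each comparison configuration has density at most $4/(1-3\varepsilon)\le5$ with respect to the unconditioned law. By (S1), estimation errors at the two sampled sites therefore contribute at most $2\cdot4\cdot5\delta$.

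Finally, on $E_n$, the anchors that define the relevant values of $\eta+j\eta'$ lie in the two segments with probability tending to one as $\varepsilon\to0$. When they do and $\mathcal G$ holds, $\zeta+j\zeta'=\eta+j\eta'$ at both sites. Thus
$$\liminf_{\varepsilon\to0}\mathbb P(\mathcal E_n\mid m_1=\mathsf j)\ge c_0\mathbb P(E_n)-r_n-40\delta.$$
Together with (11) and (12), this gives
$$T\big(c_0\mathbb P(E_n)-r_n-40\delta\big)\le C+2\delta e^T.$$
Let $n\to\infty$, then $\delta\to0$, then $T\to\infty$. ∎

The order along $\gamma$ need not be $\Pi$-measurable. Nevertheless, a sampler can find both sides of $u$.

**Lemma 9.** *Let $B\subset\{g:D_g\ne0\}$ be invariant and $\Pi$-measurable. Let $E$ be an input event of positive probability on which $\gamma$ exists and $B\cap K(\gamma)\ne\varnothing$. There is a sampler whose two sites lie in $B$ and in a common tube, such that*
$$\liminf_n\mathbb P\big(E,\ g_n,k_n\in K(\gamma),\ \eta_{g_n}\ne\eta_{k_n}\big)>0.$$

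*Proof.* Shrink $E$ so that a fixed site $b$ belongs to $B\cap K(\gamma)$ on $E$. Define the sampler on $\{b\in B\}$ as follows. Take right Følner sets $\Lambda_n$, choose $y$ uniformly in $\Lambda_n$, and put
$$C_n=B\cap K_b\cap by^{-1}\Lambda_n.$$
Choose $g_n,k_n$ independently and uniformly in $C_n$. By mass transport, $B\cap K_b$ is infinite. Hence $|C_n|\to\infty$ in probability.

The transition kernel from $b$ to $g_n$ is equivariant and symmetric. Mass transport therefore lets us interchange $b$ and $g_n$. This gives (S1). It also bounds the probability in (S2) by
$$\mathbb E\big[\min(1,|H(b)|/|C_n|);\ b\in B\big]\to0.$$

Order each tube by the positions of its anchors, breaking ties by independent uniform labels. By the same interchange, the probability that $b\in B$ and fewer than $\theta|C_n|$ elements of $C_n$ precede $b$ is at most $\theta+o(1)$. The same holds for elements following $b$.

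Take $\theta=\mathbb P(E)/4$. With probability at least $\theta^2\mathbb P(E)/2-o(1)$, the event $E$ holds, $g_n$ precedes $b$, and $k_n$ follows $b$. By (S2), their anchors avoid the finite subpath joining $a_b$ to $u$, except with probability $o(1)$. They then lie on opposite sides of $u$. ∎

## 6. Proof of Theorem A

Let $A_y$ be the event that the vertex $y$ lies on an infinite path of $Y$, and define $A'_y$ likewise for $Y'$. By Lemma 5, these events have positive probability.

**Step 1: every infinite path has tube $\Gamma$.**

Fix an edge $uv$. Let $I$ be the whole label space and $I'$ any cylinder. Set
$$B=\big\{g:\ D_g\ne0,\text{ and either }|D_g'|\ne|D_g|\text{ or }\tau_g'\notin I'\big\}.$$
For $g\in B$, the value $x_g$ determines $\zeta_g$. In the first case, the sets $\{0,D_g'\}$ and $\{D_g,D_g+D_g'\}$ are disjoint. In the second case, $\zeta'_g=0$.

Lemma 8 with $j=0$ and Lemma 9 now show that $B\cap K(\gamma)=\varnothing$ almost surely on $\mathcal J$.

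Let $I'$ range over all cylinders. Almost surely on $A_u\cap A_v'$, every $g\in K(\gamma)$ satisfies
$$|D_g'|=|D_g|,\qquad\tau_g'=t'(\gamma').\tag{13}$$
In particular, $K(\gamma)\subset K'(\gamma')$. The construction is symmetric in $(Y,u)$ and $(Y',v)$, so equality holds.

Given $A_u\cap A_v'$, these two equal sets are independent. They are therefore deterministic. So for each vertex $y$, the tube of the path through $y$ is almost surely a fixed set $K^y$ on $A_y$. Moreover, $K^u=K^v$ for every edge $uv$.

By connectedness, all the sets $K^y$ coincide. By equivariance, their common value is invariant under $\Gamma$. Some tube is nonempty, so this value is $\Gamma$.

**Step 2: a contradiction with one-endedness.**

Fix $uv$ and allow all labels, so that $\mathcal J=A_u\cap A_v'$. On $\mathcal J$, (13) gives $|D_g|=|D'_g|\ne0$ at every site. At such a site $x_g$ determines the parity of $\zeta_g+\zeta_g'$, since this sum is odd exactly when $|x_g|=|D_g|$.

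Take any deterministic $g_n,k_n\to\infty$. Restrict this sampler to the $\Pi$-measurable event that $\Gamma$ is one tube and one primed tube and that $|D|=|D'|$ everywhere. Lemma 8 with $j=1$ shows that the signs
$$(-1)^{\eta_{g_n}+\eta_{k_n}}\qquad\text{and}\qquad(-1)^{\eta'_{g_n}+\eta'_{k_n}}$$
agree with conditional probability tending to one, given $\mathcal J$. They are independent given $\mathcal J$. Hence the function
$$\chi(g,k)=\mathbb E\big[(-1)^{\eta_g+\eta_k}\mid A_u\big]$$
satisfies $|\chi(g,k)|\to1$ as $g,k\to\infty$.

Let $r$ belong to a finite generating set of $\Gamma$. If $\eta_k\ne\eta_{kr}$, then $u$ lies on the finite subpath between $a_k$ and $a_{kr}$. By invariance, the probability of this tends to zero as $k\to\infty$. So $\chi(g,k)-\chi(g,kr)\to0$, uniformly in $g$.

The Cayley graph of $\Gamma$ is one-ended, being quasi-isometric to $G$. We can therefore remove a finite set so that the remainder is connected, and so that on the remainder $|\chi|>1/2$ and one step changes $\chi$ by less than one. The sign of $\chi(g,\cdot)$ is then constant there. Since $\chi(g,g)=1$, we obtain
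$$\chi(g,k)\to1\qquad(g,k\to\infty).\tag{14}$$

Finally, use the sampler constructed in Lemma 9 with $B=\{g:D_g\ne0\}$ and $E=A_u$. On $A_u$, the set $C_n$ is the whole translate $by^{-1}\Lambda_n$. Given $A_u$, the sampled sites are thus independent of the input, and they tend to infinity in probability. By (14), $\mathbb P(A_u,\ \eta_{g_n}\ne\eta_{k_n})\to0$. This contradicts Lemma 9.

The assumption of §3 is therefore false, and Theorem A follows. ∎

## 7. Finite quotients and mean currents

### Proof of Corollary C

Let $P_n(\lambda)$ be the logarithm of the monomer–dimer partition function of $G/\Delta_n$, divided by $[\Gamma:\Delta_n]$.

The proof of Lemma 2(a) applies uniformly to these quotients for large $n$. Their monomer probabilities are $\Gamma$-invariant, they satisfy $\rho_\lambda\log(1/\lambda)\le C$, and the compactness argument allows $n$ to vary. Thus
$$P_n(0)\le P_n(\lambda)\le P_n(0)+C\lambda\qquad(0<\lambda\le1).$$

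For fixed $\lambda>0$, every limit point of the lifted monomer–dimer measures is Gibbs, and so equals $\mu_\lambda$. Hence the derivatives of $P_n$ with respect to $\log\lambda$ converge boundedly to $\rho_\lambda$. As $\lambda\to\infty$, both $P_n(\lambda)$ and $P(\lambda)$ equal $|V(G)/\Gamma|\log\lambda+o(1)$, uniformly in $n$. Integrating gives $P_n(\lambda)\to P(\lambda)$. It follows that $P_n(0)\to P$.

Let $\nu_n$ be the lifted dimer measure, and fix a finite $\Lambda\subset\Gamma$. For large $n$, apply Shearer's inequality to the translates of $\Lambda$ in $\Gamma/\Delta_n$. It shows that $P_n(0)$ is at most $H(\nu_n|_\Lambda)/|\Lambda|$ plus the weight term of $\nu_n$.

Pass to a limit point $\nu$ and take the infimum over $\Lambda$. This gives $\Phi(\nu)\ge P$, so $\nu=\mu$. ∎

### Patching

Now let $\Gamma=\mathbb Z^d$ with $d\ge2$, and write $|x|=\|\operatorname{pos}(x)\|_\infty$. The next lemma is a version, for arbitrary periodic graphs, of the patching theorem of [CSW] for $\mathbb Z^3$.

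**Lemma 10.** *Let $M,M'$ be ergodic random perfect matchings with the same mean current $s\in\operatorname{int}\mathcal N$, and let $0<\delta<1/2$. For large $n$ there is a set of good matchings, of probability at least $1-\delta$ under each law, with the following property. If $M$ and $M'$ are good, some perfect matching agrees with $M'$ at all black $x$ with $|x|\le(1-\delta)n$, and with $M$ at all black $x$ with $|x|>n$.*

*Proof.* Remove the prescribed edges and their endpoints. The remaining finite graph has equally many black and white vertices. Suppose it has no perfect matching. By Hall's theorem it has a black set $X$ whose neighbourhood $X^+$ in that graph satisfies $|X^+|<|X|$. Put $S=X\cup X^+$ and
$$\Sigma_k=\big\{x:\big||x|-(1-\delta/2)n\big|\le k\big\}.$$
Let $b(k)$ count the boundary edges of $S$ in $G$ whose white endpoint lies in $\Sigma_k$.

By (H) and since $s$ is interior, there is an invariant fractional perfect matching $\bar z$ with mean current $s$ that is positive on every edge.

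Take a nonnegative partition of unity $\phi_-+\phi+\phi_+=1$ on the vertices. Require $\phi_-=1$ on the inner side of $\Sigma_{\delta n/3}$ and $\phi_+=1$ on its outer side. For any fractional perfect matching $z$ and any function $\psi$,
$$\sum_{X^+}\psi-\sum_X\psi=\sum_{xy}z_{xy}\psi(y)\big(1_{X^+}(y)-1_X(x)\big)+\sum_{x\in X}\sum_yz_{xy}\big(\psi(y)-\psi(x)\big),$$
where $x$ denotes the black endpoint.

Apply this to $(M',\phi_-)$, $(\bar z,\phi)$ and $(M,\phi_+)$. In each case, $x\in X$ and $z_{xy}\psi(y)>0$ imply $y\in X^+$. So all terms of the first sum on the right are nonnegative. Adding the three identities gives
$$1+c\sum_{xy\in\partial S}\phi(y)\le\sum_{x\in X}\Psi(x)=-\sum_{\text{black }x\notin X}\Psi(x),\tag{15}$$
where
$$\Psi(x)=\sum_y\Big[(\bar z-M)_{xy}\big(\phi_+(y)-\phi_+(x)\big)+(\bar z-M')_{xy}\big(\phi_-(y)-\phi_-(x)\big)\Big].$$
The equality in (15) holds because $\phi_-$ and $1-\phi_+$ have finite support, and a difference of fractional perfect matchings sums to zero at every vertex.

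*Sharp cutoffs.* Take indicator functions, with $\phi=1_{\Sigma_k}$ and $C\le k\le\delta n/3$. Let $v(k)$ be either $|S\cap\Sigma_k|$ or $|\Sigma_k\setminus S|$. Then (15) gives
$$1+b(k)\le C\big(v(k+C)-v(k-C)\big).$$
In particular, $b(\delta n/3)\le Cn^{d-1}$.

The isoperimetric inequalities of $\mathbb Z^d$ hold in $G$ up to constants and bounded enlargements, because vertices with nearby positions are joined by paths of bounded length. Apply the usual inequality to the set counted by $v(k)$. We get
$$1+v(k)^{1-1/d}\le C\big(v(k+C)-v(k-C)\big).$$
Iteration gives $v(k)\ge ck^d$ for large $k$.

So both $S$ and its complement have at least $c_\delta n^d$ vertices in $\Sigma_{\delta n/9}$. Since $d\ge2$, this shell is a connected union of $O_\delta(1)$ overlapping cubes of side comparable to $\delta n$. Its relative isoperimetric inequality gives
$$b(\delta n/8)\ge c_\delta n^{d-1}.\tag{16}$$

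*Smooth cutoffs.* Now let $\phi_\pm$ be fixed smooth functions of $\operatorname{pos}(x)/n$ that vary only in $\Sigma_{\delta n/4}$, with $\phi=1$ on $\Sigma_{\delta n/8}$. Partition $\mathbb Z^d$ into cubes $R$ of side $L$. Let $J_R(M)$ be the sum of $\vec f$ over the edges of $M$ with black endpoint in $R$, minus $L^ds$. Taylor expansion gives
$$\Big|\sum_{x\in R}\Psi(x)\Big|\le\frac{C_\delta}n\big(|J_R(M)|+|J_R(M')|\big)+O_{\delta,L}(n^{-2}).$$

Since $b(\delta n/3)\le Cn^{d-1}$, all but $O_L(n^{d-1})$ of the cubes meeting the support of $\Psi$ lie entirely inside or entirely outside $S$. Also $|\Psi|\le C_\delta/n$. So (15) and (16) imply
$$c_\delta n^{d-1}\le\frac{C_\delta}n\sum_R\big(|J_R(M)|+|J_R(M')|\big)+O_{\delta,L}(n^{d-2}),\tag{17}$$
where the sum is over the cubes meeting $[-n,n]^d$.

Call $M$ good if $\sum_R|J_R(M)|\le c_\delta n^d/(4C_\delta)$, with the constants of (17). The mean ergodic theorem gives $\mathbb E|J_R|=o(L^d)$ under both laws. For large fixed $L$, good matchings therefore have probability at least $1-\delta$. For two good matchings and large $n$, (17) is impossible. ∎

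### Proof of Theorem B

The maximum of $\Phi$ at a given mean current is a concave function on $\mathcal N$. At the interior point $s$ it has a supergradient $-\xi$. So every maximizer at $s$ is an equilibrium state for the weights $w_fe^{\xi\cdot\vec f}$.

By Theorem A, there is exactly one such maximizer $\mu_s$. It is tail trivial, and hence ergodic. It is also Gibbs for $w$, because the sum of $\vec f$ over a perfect matching of a finite vertex set depends only on that set.

Let $\nu$ be any ergodic Gibbs measure with mean current $s$. Take $M\sim\nu$ and $M'\sim\mu_s$. Write $M_{[n]}$ for the edges of $M$ at black vertices with $|x|\le n$. Let $Z(M)$ be the total weight of all possible values of $M_{[n]}$, given the other edges. The Gibbs property gives
$$H(M_{[n]})+\mathbb E\log w(M_{[n]})\ge\mathbb E\log Z(M).$$

We always have $\log Z(M)\ge-Cn^d$. If $M$ is good, Lemma 10 gives
$$Z(M)\ge e^{-C\delta n^d}\sum_\alpha w(\alpha),$$
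where $\alpha$ ranges over the restrictions $M'_{[(1-\delta)n]}$ of good matchings. These patterns have $\mu_s$-probability at least $1-\delta$. The finite variational inequality therefore gives
$$\log\sum_\alpha w(\alpha)\ge(2n)^d\big(\Phi(\mu_s)-C\delta-o(1)\big).$$
Here $C$ does not depend on $\delta$.

Combining these bounds yields $\Phi(\nu)\ge\Phi(\mu_s)-C\delta$. Let $\delta\to0$. Then $\nu$ is a maximizer at $s$, so $\nu=\mu_s$. ∎
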